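\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}

\title{Mean Convex Neighborhoods and Uniqueness through Singularities for Fractional Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the analogue of the mean convex neighborhood conjecture for fractional mean curvature flow, in every dimension and for every order $s\in(0,1)$. If a level set flow is close, at one time and one scale, to a mean convex set such as a slab or a round cylinder, then it becomes mean convex nearby and remains so through its singularities. No regularity is assumed. We deduce that the flow cannot fatten as long as its singularities are of mean convex or mean concave type. The proof uses neither a monotonicity formula nor a classification of ancient solutions.
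\end{abstract}

\section{Introduction}

Let $d\geq2$, $s\in(0,1)$ and $K(z)=|z|^{-d-s}$. The first variation of the fractional perimeter $\int_E\int_{E^c}K(x-y)\,dx\,dy$ is the fractional mean curvature
\begin{equation}
H_s(x,E)=P.V.\int_{\R^d}K(y-x)\big(1-2\cdot\1_E(y)\big)\,dy .
\end{equation}
We study sets whose boundary moves by
\begin{equation}\label{e:flow}
\partial_tx=-H_s(x,E_t)\,\nu ,
\end{equation}
where $\nu$ is the outer normal. The flow is invariant under the rescaling $E_t\mapsto\lambda^{-1}E_{\lambda^{1+s}t}$. It develops singularities, even in the plane, and is continued past them by the level set method. Given a solution $U$ of the level set equation with bounded Lipschitz initial data, we write
\[
E_t=\{U(t,\cdot)>0\},\qquad F_t=\{U(t,\cdot)\geq0\},\qquad \Gamma=\{U=0\},\qquad\Gamma_t=F_t\setminus E_t .
\]
We call $E_t$ and $F_t$ the inner and outer flows. The flow \emph{fattens} if $\Gamma$ has interior points in space-time, which means that the evolution is not unique. The facts we need about $U$ are collected in the appendix.

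Cameron \cite{Cam} showed that a set at finite distance from a Lipschitz subgraph becomes a Lipschitz subgraph in finite time. His theorem applies separately to the inner and outer flows, and it leaves open what happens at a singularity and whether the two flows agree afterwards. We address these questions by proving a local regularization theorem in which \emph{time} is the graph direction.

The flow is \emph{mean convex with speed $c>0$} in a space-time region if, for any two points $(t+\tau,x)$ and $(t,y)$ of the region with $|x-y|\leq c\tau$,
\begin{equation}\label{e:meanconvex}
x\in E_{t+\tau}\ \Rightarrow\ y\in E_t,\qquad\quad x\in F_{t+\tau}\ \Rightarrow\ y\in F_t .
\end{equation}
This is the weak form of $H_s\geq c$. It says that both flows have $1/c$-Lipschitz arrival times in the region.

An open set $M$, equal to the interior of its closure, is \emph{strictly mean convex} if the flow starting from $(M,\overline M)$ is $E_t=\{u>t\}$, $F_t=\{u\geq t\}$ for $t>0$, with $u:\R^d\to[0,\infty)$ locally Lipschitz. Every product $M=M'\times\R^{d-k}$ with $M'\subset\R^k$ smooth and bounded and $H_s>0$ on $\partial M$ is strictly mean convex (Lemma \ref{l:cylinder}). This includes balls, round cylinders and slabs. Finally, $(E_0,F_0)$ is \emph{$\varepsilon$-close} to $M$ if
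\[
\{\dist(\cdot,M^c)\geq\varepsilon\}\cap B_{1/\varepsilon}\subseteq E_0,\qquad F_0\cap B_{1/\varepsilon}\subseteq\{\dist(\cdot,M)\leq\varepsilon\}.
\]

\begin{theorem}\label{t:main}
Let $M$ be strictly mean convex with arrival time $u$. Let $Q=[t',t'']\times\overline B_\varrho$ with $t'>0$, and let $L$ be larger than the Lipschitz constant of $u$ in $B_{2\varrho}$. There is $\varepsilon>0$ such that every level set flow whose initial data are $\varepsilon$-close to $M$ is mean convex with speed $1/L$ in $Q$.
\end{theorem}

The initial set is arbitrary outside $B_{1/\varepsilon}$ and within distance $\varepsilon$ of $\partial M$. The cylinder $Q$ may contain singularities, and it may extend beyond the extinction time of $M$. In particular, a neck which is close enough to a slab or a cylinder is mean convex before, during and after pinching off, whatever the rest of the set does.

We call $M$ a \emph{blow-up} at $(t_0,x_0)\in\Gamma$, $t_0>0$, if for some $\lambda_n,\varepsilon_n\to0$ the sets $\lambda_n^{-1}(E_{t_n}-x_0)$, $\lambda_n^{-1}(F_{t_n}-x_0)$, with $t_n=t_0-\lambda_n^{1+s}$, are $\varepsilon_n$-close to $M$. The point is \emph{regular} if some blow-up is a half-space. It is of \emph{mean convex type} if some blow-up is strictly mean convex, and of \emph{mean concave type} if it is of mean convex type for $-U$. These notions involve one sequence of scales, and only times before $t_0$. Applying Theorem \ref{t:main} to the rescaled flows with $Q=[\frac12,2]\times\overline B_1$ gives the following.

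\begin{corollary}[Mean convex neighborhoods]\label{c:nbhd}
Let $(t_0,x_0)$ be of mean convex type. For every $c>0$, the flow is mean convex with speed $c$ in some space-time neighborhood of $(t_0,x_0)$.
\end{corollary}

Our second theorem says that the flow is well posed through such singularities.

\begin{theorem}\label{t:unique}
Let $F_0$ be compact, and let $T$ be the supremum of the times $t$ for which $\Gamma\cap((0,t)\times\R^d)$ has empty interior. If $0<T<\infty$, then some point of $\{T\}\times\Gamma_T$ is neither regular, nor of mean convex type, nor of mean concave type.
\end{theorem}

For a smooth initial set one has $T>0$, by short time existence \cite{JL} and the comparison principle.

\begin{remark}
Theorem \ref{t:main} is false for classical mean curvature flow. A set bounded by three nearby concentric spheres is close to a ball, but the spheres evolve independently and the middle one has the wrong orientation. Under \eqref{e:flow} such sheets attract each other and cancel.
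\end{remark}

\subsection{Background}

The fractional perimeter was introduced in \cite{CRS}. The flow \eqref{e:flow} arises as a limit of threshold dynamics \cite{CS}, and its level set theory is developed in \cite{Imb,CMP}. Neckpinch singularities were constructed in \cite{CSV}, and examples of fattening in \cite{CDNV}. Sets with positive curvature on their \emph{whole} boundary keep this property and do not fatten \cite{CDNV,CN22}. Recently Cesaroni and Novaga \cite{CN26} showed that the shrinking sphere is unstable for small $s$, and constructed convex shrinkers which are not round. These shrinkers, and the cylinders over them, are admissible blow-ups in Corollary \ref{c:nbhd}.

For classical mean curvature flow, Ilmanen conjectured that a cylindrical singularity has a mean convex neighborhood \cite{Ilm}. This was proved for surfaces by Choi, Haslhofer and Hershkovits \cite{CHH}, for necks in all dimensions by the same authors with White \cite{CHHW}, and for general cylinders by Bamler and Lai \cite{BaL}. Hershkovits and White \cite{HW} showed that mean convex neighborhoods rule out fattening. The proofs of the conjecture rest on Huisken's monotonicity formula and on a classification of ancient solutions. Neither is available for \eqref{e:flow}, and we are not aware of earlier results that derive local mean convexity, or uniqueness, from a blow-up. Unlike the classical proofs, ours does not identify the limit flows near the singularity. We also make no claim about which singularities occur generically.

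\subsection{Argument Outline}

In the language of \cite{Cam}, closeness to a mean convex flow gives the space-time track the modulus of continuity $\varepsilon+Lr$ in the time direction. We must remove the $\varepsilon$ (Theorem \ref{t:modulus}). From \cite{Cam}, and through it from Kiselev \cite{Kis}, we take the breakthrough argument and the reduction to level sets of measure zero. Improving approximate monotonicity by comparison with dilations of variable radius is an idea of Caffarelli \cite{Caf}.

The time direction brings two new difficulties. First, the speed is unbounded near singularities, so a small shift in time can move the boundary a long way. Where the speed is large, we obtain a gain which is superlinear in the speed from the Borell--Brascamp--Lieb inequality. That inequality was applied to this flow in \cite{CNR}, to show that convexity is preserved. Where the speed is moderate, we obtain a gain from the volume swept out by the flow.

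Second, we compare the flow at two different times, so the contributions of distant points to the curvature do not cancel. They also have no regularity in time. Their difference is, however, a time derivative up to a term with a good sign, and we build its primitive into the modulus.

Section 2 states the quantitative theorem and Section 3 contains the curvature estimates. Sections 4 and 5 carry out the breakthrough argument. Section 6 proves Theorem \ref{t:main}, and Section 7 proves Theorem \ref{t:unique}.

\section{Moduli of Continuity in Time}

We write $F_t$ and $G_t$ for the time slices of sets $\cF,\cG\subseteq\R\times\R^d$. It is convenient to allow a constant drift $e$ with $|e|\leq1$, which amounts to translating a solution of \eqref{e:flow} with velocity $e$.

\begin{definition}\label{d:sub}
A closed set $\cF$ is a \emph{subsolution} if the following holds. Let $\varphi$ be $C^1$, with continuous second derivatives in space. If $(t,x)\in\cF$ is a local maximum of $\varphi$ on $\cF\cap\{t'\leq t\}$ and $\nabla\varphi(t,x)\neq0$, then at this point
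\begin{equation}\label{e:visc}
\partial_t\varphi\geq|\nabla\varphi|\,H_s(x,F_t)-e\cdot\nabla\varphi .
\end{equation}
A \emph{thin flow} is a pair of subsolutions $(\cF,\cG)$ with the same drift, whose union is the whole space-time slab and whose intersection has measure zero. We set $E_t=\R^d\setminus G_t$.
\end{definition}

Here $F_t$ has an exterior tangent ball at $x$, so $H_s(x,F_t)$ exists in $(-\infty,\infty]$. For all but countably many $\gamma$, the pair $(\{U\geq\gamma\},\{U\leq\gamma\})$ is a thin flow (Lemma \ref{l:levelsub}).

\begin{theorem}\label{t:modulus}
For $0<L<L'$ there are $R\geq8$ and $\varepsilon>0$, depending only on $d,s,L,L'$, with the following property. Let $(\cF,\cG)$ be a thin flow on $(-1,1)$. Suppose that for all $(t_1,x)\in\cF$ and $(t_2,y)\in\cG$,
\begin{align}
t_1-t_2&\leq\varepsilon+L|x-y|&&\text{if }x,y\in B_2,\label{e:hyp1}\\
t_1-t_2&\leq\varepsilon&&\text{if }x=y\in B_R.\label{e:hyp2}
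\end{align}
Then $t_1-t_2\leq L'|x-y|$ whenever both points lie in $\Omega=[-\frac12,\frac12]\times\overline B_1$.
\end{theorem}

We begin with two properties of a single subsolution. In Sections 2 and 3, constants depend only on $d$ and $s$.

\begin{lemma}\label{l:ball}
If $\cF$ is a subsolution, then $t\mapsto\min\{1,\dist(x,F_t)\}^{1+s}+Ct$ is nondecreasing for every $x$. In particular, every point of $\cF$ is a limit of points of $\cF$ at earlier times.
\end{lemma}

\begin{proof}
Suppose that a ball $B_{\varrho(t)}(x)$ with $0<\varrho\leq1$ touches $F_t$ for the first time. Then \eqref{e:visc}, with $\varphi(t,y)=\varrho(t)-|y-x|$, gives $\varrho'\geq-C_1\varrho^{-s}$. So a ball shrinking by $\varrho'=-2C_1\varrho^{-s}$ never touches.
\end{proof}

The next lemma is a parabolic relative of the density estimates in \cite{CRS,Tho}.

\begin{lemma}\label{l:density}
Let $\cF$ be a subsolution, $(t,x)\in\cF$ and $q\leq1$. Then the set
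$S=\overline B_q(x)\cap\bigcup\{F_{t'}:t-q^{1+s}\leq t'\leq t\}$
has measure at least $cq^d$.
\end{lemma}

\begin{proof}
Suppose $|S|\leq\eta^2q^d$ with $\eta$ small. By the weak type inequality, there is $x'\notin S$ with $|x'-x|<q_1:=C\eta^{1/d}q$ at which the maximal function of $\1_S$ is at most $\eta$. Let $B_{\varrho}(x')$ grow by $\varrho'=\varrho^{-s}$, from a radius smaller than $\dist(x',S)$ to the radius $q_1$ at time $t$. This takes less time than $q^{1+s}$. Since $x\in F_t$, the ball touches $F_{t'}$ for a first time $t'$, at some point $y$.

We estimate $H_s(y,F_{t'})$ using the exterior ball in $B_{\kappa\varrho}(y)$, and the maximal function in $B_{q/2}(y)\setminus B_{\kappa\varrho}(y)$. This gives
\[
H_s(y,F_{t'})\geq-C\kappa^{1-s}\varrho^{-s}+(c-C\eta\kappa^{-d})(\kappa\varrho)^{-s}-Cq^{-s}.
\]
Choosing first $\kappa$ and then $\eta$ small makes the right side at least $3\varrho^{-s}$. Then \eqref{e:visc} gives $\varrho^{-s}\geq3\varrho^{-s}-1$, which is false.
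\end{proof}

\section{Curvature Estimates}

Fix a smooth, radially nonincreasing cutoff $\zeta$ with $\1_{B_1}\leq\zeta\leq\1_{B_2}$. For $\rho>0$ let $K^{\leq\rho}=K\zeta(\cdot/\rho)$ and $K^{>\rho}=K-K^{\leq\rho}$, and write
\[
h(S)=P.V.\int K^{\leq\rho}\,(1-2\cdot\1_S)
\]
for the truncated curvature of $S$ at the origin. The first estimate says that dilating a set lowers its curvature by a definite amount.

\begin{lemma}\label{l:gain}
Let $4a\leq\rho$ and $|\nu|=1$. Let $F$ be closed and $E$ open, with $0\in F$, $0\notin E$ and $F+B_a(-a\nu)\subseteq E$. Suppose $h(F)$ and $h(E)$ are finite. Then $F\subseteq E$ up to a null set, and
\[
h(F)-h(E)\geq c\min\big\{|h(F)|,\ a|h(F)|^{1+1/s}\big\}-Ca\rho^{-1-s}.
\]
\end{lemma}

\begin{proof}
We have $F-t\nu\subseteq E$ for small $t>0$, and letting $t\to0$ gives the first claim. Hence $h(F)\geq h(E)$. The hypotheses also hold for $(E^c,F^c,-\nu)$, so it is enough to treat the case $h(F)>0$.

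Let $F'=F\cap\overline B_{\rho/2}$, so that $h(F)\leq H_s(0,F')<\infty$. For $\lambda\in(0,1)$,
\[
D:=F'+B_a(-a\nu)=(1-\lambda)S_0+\lambda S_1,\qquad S_0=\frac{F'}{1-\lambda},\quad S_1=B_{a/\lambda}\Big(-\frac a\lambda\nu\Big).
\]
Let $m_\epsilon$ be the measure with density $(|z|^2+\epsilon^2)^{-(d+s)/2}$. The power $-1/(d+s)$ of this density is convex, so the Borell--Brascamp--Lieb inequality \cite{Bor,BrL} gives
\[
m_\epsilon(D)\geq\big((1-\lambda)m_\epsilon(S_0)^{-1/s}+\lambda m_\epsilon(S_1)^{-1/s}\big)^{-s}.
\]
If $S$ has an interior or exterior tangent ball at $0$, then $m_\epsilon(\R^d)-2m_\epsilon(S)\to H_s(0,S)$ as $\epsilon\to0$. This follows by subtracting the tangent half-space and using monotone convergence. Thus $m_\epsilon(S_0)$ and $m_\epsilon(S_1)$ tend to infinity with bounded difference, and the mean above differs from their arithmetic mean by $o(1)$. In the limit,
\[
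H_s(0,D)\leq(1-\lambda)H_s(0,S_0)+\lambda H_s(0,S_1)=(1-\lambda)^{1+s}H_s(0,F')+C\lambda^{1+s}a^{-s}.
\]
Taking $\lambda=c\min\{1,a\,h(F)^{1/s}\}$ gives $H_s(0,F')-H_s(0,D)\geq\lambda h(F)/2$.

Finally, $D\subseteq E\cap B_\rho$, and $D\setminus F'$ is contained in the union of $E\setminus F$ and the shell $B_{\rho/2+2a}\setminus B_{\rho/2}$. Therefore $H_s(0,F')-H_s(0,D)\leq h(F)-h(E)+Ca\rho^{-1-s}$.
\end{proof}

We next consider barriers of the form $|x-y|>\Phi(t_1,t_2,x)$, for $(t_1,x)\in\cF$ and $(t_2,y)\in\cG$. The function $\Phi$ is always $C^1$, with continuous second derivatives in $x$, and we write $\partial_i=\partial_{t_i}$. Two such points form a \emph{first contact} at scale $\rho$ if $|x-y|=\Phi(t_1,t_2,x)$, while $|x'-y'|\geq\Phi(t_1',t_2',x')$ for all $(t_1',x')\in\cF$ and $(t_2',y')\in\cG$ with $|x'-x|<3\rho$, $t_1'$ near $t_1$, and $t_2'\leq t_2$ near $t_2$.

\begin{proposition}\label{p:contact}
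There is $c_*>0$ such that the following holds. Let $0<b\leq c_*a$, $2a\leq\bar a\leq c_*r$ and $10r\leq\rho\leq1$. Let $\cF,\cG$ be subsolutions with the same drift, let $E_t=\R^d\setminus G_t$, and let $(t_1,x)$, $(t_2,y)$ be a first contact at scale $\rho$. Suppose that $\phi=\Phi(t_1,t_2,\cdot)$ satisfies
\[
2a\leq\phi\leq\bar a,\qquad|D^i\phi|\leq br^{-i}\quad(i=1,2)\qquad\text{in }B_{3\rho}(x).
\]
Let $\nu=(y-x)/|y-x|$. Then at the contact
\begin{equation}\label{e:contact}
(\partial_1+\partial_2)\Phi\geq2K^{>\rho}*(\1_{E_{t_2}}-\1_{F_{t_1}})(x)+cg-C\big(br^{-1-s}+\bar a\rho^{-1-s}\big),
\end{equation}
where $g$ may be taken to be $0$ or either of the following.
\begin{itemize}
\item[(a)] $g=\min\{v,av^{1+1/s}\}$, if $0\leq v\leq-\partial_2\Phi-C\rho^{-s}$.
\item[(b)] $g=r^{-d-s}\,|\{w\in B_{3r}(x)\setminus F_{t_1}:w+a_0\nu\in E_{t_2}\}|$, if $|a_0-\phi(x)|\leq b$ and $w+a_0\nu\in E_{t_2}$ for all $w\in F_{t_1}\cap B_{4r}(x)$.
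\end{itemize}
\end{proposition}

\begin{proof}
Take $x=0$, and write $F=F_{t_1}$, $E=E_{t_2}$, $E'=E-y$, $p=\nabla\phi(0)$ and $\kappa=|\nu+p|$. Applying \eqref{e:visc} to $\Phi-|x-y|$ in each pair of variables gives
\[
\partial_1\Phi\geq\kappa H_s(0,F)-e\cdot(\nu+p),\qquad\partial_2\Phi\geq-H_s(y,E)+e\cdot\nu .
\]
So $h(F)$ and $h(E')$ are finite, and $h(E')\geq-\partial_2\Phi-C\rho^{-s}$. Since $|p|\leq b/r$, $|y|\leq\bar a$ and $\|\nabla K^{>\rho}\|_{L^1}\leq C\rho^{-1-s}$, adding the two inequalities gives
\begin{equation}\label{e:sum}
(\partial_1+\partial_2)\Phi\geq\kappa h(F)-h(E')+2K^{>\rho}*(\1_E-\1_F)(0)-C\big(br^{-1-s}+\bar a\rho^{-1-s}\big).
\end{equation}

We now move $F$ by a map which is conformal at the origin. Let $S$ be $\kappa$ times a rotation, with $S^T\nu=\nu+p$ and $|S-I|\leq C|p|$. Let $\pi$ be the projection onto $\nu^\perp$, let $n(w)$ be the unit vector in the direction of
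\[
\nu+\zeta(w/r)\,\frac{\pi(S-I)w}{\phi(0)-a},
\]
and set $X(w)=(\phi(w)-a)\,n(w)$. Then $DX(0)=S-I$, and $|D^iX|\leq Cbr^{-i}$ in $B_{3\rho}$ for $i=1,2$. The map $\Psi(w)=w+X(w)-X(0)$ is a diffeomorphism onto its image. Let $F'=\Psi(F\cap\overline B_{5\rho/2})$. Since $B_{\phi(w)}(w)\subseteq E$ for $w\in F\cap B_{3\rho}$, we have
\[
F'+B_a(-a\nu)\subseteq E',\qquad0\in F',\qquad0\notin E'.
\]
Because $D\Psi(0)=S$ is a similarity,
\[
\big|K^{\leq\rho}(\Psi(w))\det D\Psi(w)-\kappa^{-s}K^{\leq\rho}(w)\big|\leq C\,\frac br\min\Big\{\frac{|w|}r,1\Big\}K(w).
\]
The right side is integrable because $s<1$. Changing variables, we get $|h(F')-\kappa^{-s}h(F)|\leq Cbr^{-1-s}$.

Let $g_0=h(F')-h(E')\geq0$. Then
\[
\kappa h(F)-h(E')\geq g_0-C\frac br|h(F')|-Cbr^{-1-s}.
\]
If $|h(F')|\leq r^{-s}$, the middle term is $O(br^{-1-s})$. Otherwise Lemma \ref{l:gain} gives $g_0\geq c(a/r)|h(F')|-Ca\rho^{-1-s}$, and half of $g_0$ absorbs the middle term when $c_*$ is small. Together with \eqref{e:sum}, this proves \eqref{e:contact} with $g_0/2$ in place of $cg$.

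Case (a) now follows from Lemma \ref{l:gain}, since $h(F')\geq h(E')\geq v$. For (b), let $\1_{B_{3r}}\leq k\leq\1_{B_{4r}}$ with $|\nabla k|\leq C/r$. As $F'\subseteq E'$ up to a null set,
\[
g_0\geq cr^{-d-s}\int k(w)\big(\1_E(\Psi(w)+y)-\1_F(w)\big)\,dw .
\]
On $B_{5r}$, the maps $\Psi(w)+y$ and $w+a_0\nu$ differ by $O(b)$, and their derivatives differ by $O(b/r)$. Replacing the first by the second therefore changes the integral by $O(br^{d-1})$. The new integrand is nonnegative, which gives (b).
\end{proof}

\section{Construction of the Modulus and Breakthrough Argument}

We now begin the proof of Theorem \ref{t:modulus}. Fix
\[
\mu=\frac{s(1-s)}{100},\qquad\alpha=\frac{7\mu}{1-s},\qquad\beta=\frac{(1-s)\mu}4,\qquad c_0=\frac1{L'} .
\]
In this section and the next, constants may also depend on $c_0$.

\subsection{The modulus}

Let $\chi=\1_\cF$. For $q\in2^{\mathbb Z}$ let $K_q=K^{\leq q}-K^{\leq q/2}\geq0$, so that $K=\sum_qK_q$ and $\|D^iK_q\|_{L^1}\leq Cq^{-s-i}$. Let $\ell_q=\min\{q^{1/\mu},2\varepsilon\}$, and define delayed averages by
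\[
\chi_q(t,x)=\frac1{\ell_q}\int_{\ell_q}^{2\ell_q}\chi(t-l,x)\,dl\quad\text{if }q\leq R/8,\qquad\chi_q=1\quad\text{if }q>R/8 .
\]
The correction which accounts for distant points is
\begin{equation}\label{e:P}
P(t_1,t_2,x)=2\sum_q\int_{t_2}^{t_1}K_q*(\chi_q-\chi)(t,x)\,dt .
\end{equation}
Let $\tau=t_1-t_2\in(0,1)$. The time integral of $\chi_q-\chi$ is at most $\tau$ in absolute value. If $q\leq R/8$ it telescopes, and it is also at most $2\ell_q$. Hence $P$ is continuous, it is additive over adjacent time intervals, and
\begin{equation}\label{e:Pbounds}
|P|+|D_xP|+|D_x^2P|\leq C\tau^{1-3\mu},\qquad|P|\leq C\varepsilon^{1-\mu}+CR^{-s}\tau .
\end{equation}
The terms with $q\leq\rho$ contribute at most $C\rho^{1/\mu-1}$ to $P$.

For $\tau^2\leq\sigma\leq\tau$ and $\theta>0$, set
\[
\omega(\tau,\sigma)=c_0\tau+\tau^{1+\beta}-\tau^{1+2\beta}\log\frac\tau\sigma,\qquad\delta_\theta(t,x)=\theta+\dist((t,x),\Omega)^{1/\beta}.
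\]
Note that $\omega\geq c_0\tau$ for small $\tau$. The function $\delta_\theta$ is the smallest time shift that we control, and $\sigma$ will measure the distance to this threshold.

A \emph{pair} consists of points $(t_1,x)\in\cF$ and $(t_2,y)\in\cG$ with $\tau=t_1-t_2\in(0,4\sqrt\varepsilon\,]$. We set $\sigma=\tau-\delta_\theta(t_2,x)$, and call the pair \emph{$\theta$-bad} if
\[
\sigma\geq\tau^2\qquad\text{and}\qquad|x-y|\leq\omega(\tau,\sigma)+P_+(t_1,t_2,x),
\]
where $P_+=\max\{P,0\}$. Both points of a bad pair are close to $\Omega$ when $\varepsilon$ is small. By \eqref{e:hyp1} and \eqref{e:Pbounds}, if we choose $R$ large and then $\varepsilon$ small, no bad pair has $\tau\geq\sqrt\varepsilon$.

It is enough to show that there are no $\theta$-bad pairs for any $\theta>0$. Indeed, letting $\theta\to0$ then gives $|x-y|\geq c_0\tau$ in $\Omega$ for $\tau\leq4\sqrt\varepsilon$, and larger $\tau$ are covered by \eqref{e:hyp1}.

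\subsection{The breakthrough}

Suppose that bad pairs exist. By compactness there is a largest $\theta>0$ for which one exists. Fix this $\theta$ and write $\delta=\delta_\theta$. A pair with parameters $\sigma'>\tau'^2$ is not bad for any slightly larger $\theta$, so it satisfies
\begin{equation}\label{e:star}
|x-y|\geq\omega(\tau',\sigma')+P_+(t_1,t_2,x)>0 .
\end{equation}
Together with \eqref{e:hyp2}, this shows that
\begin{equation}\label{e:order}
w\in F_{t+l}\ \Rightarrow\ w\in E_t\qquad\text{if }w\in B_R\text{ and either }l>\varepsilon\text{ or }l-l^2>\delta(t,w).
\end{equation}

Fix a $\theta$-bad pair $(t_0+\tau,x_0)$, $(t_0,y_0)$. From now on $\tau$ and $\sigma$ refer to this pair, and $\tau',\sigma'$ to other pairs. Since $\tau<\sqrt\varepsilon$, we may assume that $\tau$ is as small as we like, and $o(\cdot)$ refers to $\tau\to0$. Set
\[
\omega_*=\omega(\tau,\sigma),\qquad b_0=\tau^{1+\beta},\quad b_1=\tau^{1+3\beta/2},\quad b_2=\tau^{1+2\beta},\qquad V=\frac{b_2}\sigma .
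\]
The number $V$ is the slope of $\omega$ in $\sigma$, and plays the role of the speed at the bad pair. Since $\delta(t_0,x_0)\leq\tau$,
\begin{equation}\label{e:deltalip}
|\nabla_{t,x}\delta|\leq C\tau^{1-\beta}\qquad\text{within distance }\tau^\beta\text{ of }(t_0,x_0).
\end{equation}

\begin{lemma}\label{l:fast}
$V\leq\tau^{-s-\beta}$.
\end{lemma}

\begin{proof}
Otherwise $\sigma<\tau^{1+s+3\beta}$. Apply \eqref{e:star} to $(t_0+\tau,x_0)$ and any point of $\cG$ at time $t_0-\sigma$. Here $\tau'=\tau+\sigma$, and $\sigma'=(2+o(1))\sigma$ by \eqref{e:deltalip}. By \eqref{e:Pbounds}, $P$ changes by at most $C\sigma^{1-3\mu}=o(b_2)$. Thus
\[
\dist(x_0,G_{t_0-\sigma})\geq\omega_*+P_+(t_0+\tau,t_0,x_0)+b_2/2 .
\]
The right side is at least $c_0\tau$. By Lemma \ref{l:ball}, this lower bound decreases by at most $C\sigma\tau^{-s}=o(b_2)$ up to time $t_0$. So the pair is not bad.
\end{proof}

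In particular $\tau^2=o(\sigma)$. Let $\rho\in2^{\mathbb Z}$ satisfy $\rho\leq\tau^\mu\min\{V^{-1},\tau^\alpha\}<2\rho$. Our choice of exponents gives
\begin{equation}\label{e:rho}
\tau^{1-3\mu}=o(\rho),\qquad\rho\,\tau^{1-\beta}=o(\sigma).
\end{equation}
We will work in the region
\[
\cN=\{(t_1,t_2,x):|t_2-t_0|\leq\rho,\ |x-x_0|\leq5\rho,\ |\xi|\leq\tfrac18\},\qquad\xi=\frac{t_1-t_2-\tau}\sigma .
\]
By \eqref{e:deltalip} and \eqref{e:rho}, $\sigma'=(1+\xi+o(1))\sigma$ in $\cN$, so \eqref{e:star} applies there. The next lemma replaces $P$ by a function which cancels the nonlocal term in \eqref{e:contact}.

\begin{lemma}\label{l:tail}
There is a function $\tilde P$ on $\cN$, of class $C^1$ and with continuous second derivatives in $x$, such that
\begin{gather}
P\geq-o(b_2),\qquad|\tilde P-P|=o(b_2),\label{e:tail1}\\
|D_x^i\tilde P|\leq b_2\rho^{-i},\qquad|\partial_i\tilde P|\leq C\rho^{-s}\qquad(i=1,2),\label{e:tail2}\\
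(\partial_1+\partial_2)\tilde P\leq2K^{>\rho}*(\1_{E_{t_2}}-\1_{F_{t_1}})(x).\label{e:tail3}
\end{gather}
\end{lemma}

\begin{proof}
For $q\leq R/8$, the $q$-th term of \eqref{e:P} involves $\chi$ on a ball of radius $2q$ about $x$ and at nearby times. When $q>\rho$, all of these points are within distance $Cq$ of $(t_0,x_0)$. Let $C_2$ be a large constant.

\emph{Large scales: $q>C_2\tau^\mu$.} We claim that, at the relevant points, $\chi_q$ is nonincreasing in time and $\chi_q\geq\chi$. This is trivial if $q>R/8$. Otherwise it follows once \eqref{e:order} applies to all $l\in[\ell_q,2\ell_q]$. That is clear if $\ell_q=2\varepsilon$. If $\ell_q=q^{1/\mu}$, then $q$ is small and $\delta\leq C(\tau+q^{1/\beta})\leq\ell_q/2$, so \eqref{e:order} applies again. For these $q$ set $\eta_q=0$.

\emph{Intermediate scales: $\rho<q\leq C_2\tau^\mu$.} Set $\eta_q=Cq\tau^{1-\beta}$. By \eqref{e:deltalip}, we can apply \eqref{e:order} with $l=\tau'+\eta_q$, where $\tau'=t_1-t_2$. So $\chi(t+\tau'+\eta_q)\leq\chi(t)$ at the relevant points, and therefore
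\[
\int_{t_2}^{t_1}(\chi(t-l)-\chi(t))\,dt=\int_{t_2-l}^{t_2}(\chi(t)-\chi(t+\tau'))\,dt\geq-\eta_q\qquad\text{for }l\in[\ell_q,2\ell_q].
\]

In both ranges we have
\begin{equation}\label{e:delayed}
\chi_q(t_1+\eta_q,\cdot)\leq\chi_q(t_2,\cdot)\qquad\text{on the support of }K_q(x-\cdot).
\end{equation}
Moreover,
\begin{equation}\label{e:etasum}
\sum_{q>\rho}\eta_qq^{-s}\leq C\tau^{1-\beta+\mu(1-s)}=o(b_2),\qquad\sum_{q>\rho}\eta_qq^{-s-i}\leq C\tau^{1-\beta}\rho^{1-s-i}=o(b_2)\rho^{-i}
\end{equation}
for $i=1,2$. The scales $q\leq\rho$ contribute $O(\rho^{1/\mu-1})=o(b_2)$ to $P$. This proves that $P\geq-o(b_2)$.

Choose continuous functions $0\leq\chi^-\leq1-\1_\cG$ and $\1_\cF\leq\chi^+\leq1$, and define
\[
\tilde P=2\sum_{q>\rho}K_q*\Big(\int_{t_2}^{t_1+\eta_q}\chi_q\,dt-\int_{t_0}^{t_1}\chi^+\,dt+\int_{t_0}^{t_2}\chi^-\,dt\Big)(x).
\]
Then \eqref{e:tail3} follows from \eqref{e:delayed}, and $|\partial_i\tilde P|\leq C\rho^{-s}$. Because the flow is thin, we can let $\chi^\pm\to\chi$ almost everywhere. In this limit $\tilde P$ and its $x$-derivatives converge uniformly to those of the same expression with $\chi$ in place of $\chi^\pm$. For that expression the remaining bounds follow, with room to spare, from \eqref{e:etasum}, the termwise estimates behind \eqref{e:Pbounds}, and $\tau^{1-3\mu}\rho=o(b_2)$.
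\end{proof}

By \eqref{e:tail1}, the bad pair satisfies
\begin{equation}\label{e:bad}
|x_0-y_0|\leq\omega_*+\tilde P(t_0+\tau,t_0,x_0)+o(b_2).
\end{equation}

\section{Completion of the Breakthrough Argument}

We contradict \eqref{e:bad} with a barrier $\Phi$, whose form depends on the size of $V$. In both cases $\Phi$ is defined for $t_0-W\leq t_2\leq t_0$, $|x-x_0|\leq5\rho$, and $t_1-t_2$ in a closed interval around $\tau$. We will check that $|x-y|>\Phi$ when $t_2=t_0-W$, when $|x-x_0|\geq2r$, and at the ends of that interval. If $|x-y|>\Phi$ fails anywhere, there is then a smallest $t_2$ at which it fails. By Lemma \ref{l:ball} the weak inequality still holds at that time, so we have a first contact. We apply Proposition \ref{p:contact} to it with $a=c_0\tau/4$ and $\bar a=C\tau^{1-3\mu}$.

\subsection{Large speed}

Suppose $V\geq\tau^{-\alpha}$. Then $\rho$ is comparable to $\tau^\mu/V$, and $\sigma=o(b_2)$. Since $\log(1+\xi)\geq\xi-\xi^2$, the estimates \eqref{e:star} and \eqref{e:tail1} give
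\begin{equation}\label{e:base}
|x-y|\geq\omega_*+\tilde P+b_2(\xi-\xi^2)-o(b_2)\qquad\text{in }\cN .
\end{equation}
Let $r=\rho/10$, $\Lambda=\tau^{1-6\mu}V^{1+s}$ and $W=b_2/\Lambda\leq\rho$. For $|\xi|\leq\frac18$ set
\[
\Phi=\omega_*+\tilde P+b_2\Big(\xi-3\xi^2-\frac1{100}\Big)+\frac\Lambda{50}\,(t_2-t_0+W)\,\zeta\Big(\frac{x-x_0}r\Big).
\]
The last term is at most $b_2/50$, so \eqref{e:base} gives the three boundary inequalities. At the bad pair $\Phi=\omega_*+\tilde P+b_2/100$, which exceeds $|x_0-y_0|$ by \eqref{e:bad}. Hence there is a first contact.

Using $\tau^{-\alpha}\leq V\leq\tau^{-s-\beta}$ and $\alpha(\frac1s-s)\geq\alpha(1-s)=7\mu$, we find
\begin{equation}\label{e:scales}
\rho^{-s}=o(V),\qquad\Lambda=o(V),\qquad\Lambda=o(\tau V^{1+1/s}),\qquad\bar a\rho^{-1-s}=o(\Lambda).
\end{equation}
By \eqref{e:tail2} and \eqref{e:scales}, $-\partial_2\Phi\geq V(1-6\xi)-o(V)\geq V/4-o(V)$. We can therefore use Proposition \ref{p:contact}(a) with $b=Cb_2$ and $v=V/5$. The operator $\partial_1+\partial_2$ annihilates $\xi$, and \eqref{e:tail3} cancels the nonlocal term. What remains is
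\[
\frac\Lambda{50}\geq c\min\{V,\tau V^{1+1/s}\}-C\bar a\rho^{-1-s},
\]
which contradicts \eqref{e:scales}.

\subsection{Moderate speed}

Suppose $V<\tau^{-\alpha}$. Then $\rho$ is comparable to $\tau^{\alpha+\mu}$. Let $r=\tau^{2\alpha}$, so that
\begin{equation}\label{e:scales2}
r=o(\rho),\qquad\tau=o(r^{1+s}),\qquad\bar a=o(r),\qquad\bar ar=o(b_1),\qquad\bar a\rho^{-1-s}=o(b_1r^{-1-s}).
\end{equation}
Let $W=\theta_0r^{1+s}$, where $\theta_0$ is a small constant, and let
\[
a_0(t)=\omega_*+P(t+\tau,t,x_0)-b_1 .
\]
If $\lambda>0$ is small enough, then \eqref{e:star}, \eqref{e:Pbounds} and \eqref{e:tail1} show that pairs in $\cN$ with $|\tau'-\tau|\leq\lambda$ satisfy
\begin{equation}\label{e:base2}
|x-y|\geq\omega_*+\tilde P-o(b_1),\qquad\text{and}\qquad|x-y|>a_0(t_2)\ \text{ if }|x-x_0|\leq10r .
\end{equation}
The gain will come from the sets
\[
Z(t,\tau',\nu)=\{w\in B_r(x_0)\setminus F_{t+\tau'}:w+a_0(t)\nu\in E_t\}.
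\]
Let $z_\lambda(t)$ be the infimum of $|Z(t,\tau',\nu)|$ over $|\nu|=1$ and $|\tau'-\tau|\leq\lambda$. By Fatou's lemma, $|Z|$ is lower semicontinuous in $(t,\tau',\nu)$. Hence $z_\lambda$ is lower semicontinuous and increases to $z_0$ as $\lambda\downarrow0$.

\begin{lemma}\label{l:sweep}
If $\theta_0$ is small, then $z_0(t)+z_0(t+\tau)\geq c(\theta_0)\,b_0r^{d-1}$ for almost every $t\in[t_0-W,t_0-W/2]$.
\end{lemma}

\begin{proof}
We first show that $F_{t+2\tau}$ and its complement both have measure at least $c(\theta_0)r^d$ in $B_{r/4}(x_0)$. Near $(t_0,x_0)$, \eqref{e:order} holds for all $l\geq2\tau$, and $\tau=o(W)$. Apply Lemma \ref{l:density} to $\cF$ at $(t_0+\tau,x_0)$ with $q^{1+s}=W/4$. By \eqref{e:order}, the resulting set lies in $F_{t+2\tau}$. Next, by Lemma \ref{l:ball}, $G_{t_0-2W}$ contains a point within $r/16$ of $y_0$. Apply Lemma \ref{l:density} to $\cG$ at this point with $q=r/16$. By \eqref{e:order}, the resulting set is disjoint from $F_{t+2\tau}$.

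Let $b'=(2^\beta-1)b_0$, and consider the layer
\[
Y=\{w\in B_{r/4}(x_0):0<\dist(w,F_{t+2\tau})<b'\}.
\]
The Poincar\'e inequality for the function $(1-\dist(\cdot,F_{t+2\tau})/b')_+$ gives $|Y|\geq c(\theta_0)b_0r^{d-1}$.

Now apply \eqref{e:star} with $\tau'=2\tau$, for which $\sigma'\geq\tau$. We have $\omega(2\tau,\sigma')\geq2\omega_*+2b'-O(b_2)$, and $P$ is additive. Hence
\[
\dist(x,G_t)\geq a_0(t)+a_0(t+\tau)+2b'\qquad\text{for }x\in F_{t+2\tau}\cap B_r(x_0).
\]
Let $\nu,\nu'$ be unit vectors, let $w\in Y$, and put $w'=w+a_0(t+\tau)\nu'$. By the last inequality, $w'+a_0(t)\nu\in E_t$. If $w'\notin F_{t+\tau}$, then $w'\in Z(t,\tau,\nu)$. If $w'\in E_{t+\tau}$, then $w\in Z(t+\tau,\tau,\nu')$. For almost every $t$ the set $F_{t+\tau}\setminus E_{t+\tau}$ is null, and so $|Y|\leq|Z(t,\tau,\nu)|+|Z(t+\tau,\tau,\nu')|$.
\end{proof}

By Lemma \ref{l:sweep} and monotone convergence, we can fix a small $\lambda$ and a continuous function $z$ on $[t_0-W,t_0]$ with
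\[
0\leq z\leq\min\{z_\lambda,b_0r^{d-1}\},\qquad\int_{t_0-W}^{t_0}z\,dt\geq c(\theta_0)\,b_0r^{d+s}.
\]
Let $c_1\leq1$ be the constant $c$ in \eqref{e:contact}, and let $C_1$ be a large constant. Define $m$ and $n$ by
\[
m'=c_1r^{-d-s}z,\qquad n'=C_1r^{-1-s}(m+b_1),\qquad m(t_0-W)=n(t_0-W)=0 .
\]
Then $0\leq m\leq b_0$ and $m(t_0)\geq c(\theta_0)b_0$. For $|t_1-t_2-\tau|\leq\lambda$ set
\[
\Phi=\omega_*+\tilde P-b_1+m(t_2)\,\zeta\Big(\frac{x-x_0}r\Big)-n(t_2)-2b_0\,\frac{(t_1-t_2-\tau)^2}{\lambda^2}.
\]
The three boundary inequalities follow from \eqref{e:base2}.

Suppose there is a first contact. There $a_0(t_2)<\Phi\leq a_0(t_2)+m(t_2)+b_1$. So Proposition \ref{p:contact}(b) applies with $b=C(m(t_2)+b_1)$, and $g\geq r^{-d-s}z_\lambda(t_2)$. Using \eqref{e:tail3} and \eqref{e:scales2}, we obtain
\[
m'-n'\geq c_1r^{-d-s}z-Cr^{-1-s}(m+b_1),
\]
with $C$ independent of $C_1$ and $\theta_0$. This is false if $C_1>C$.

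Thus $|x-y|>\Phi$ throughout. Take $\theta_0\leq1/(2C_1)$, so that $n(t_0)\leq(m(t_0)+b_1)/2$. At the bad pair we get
\[
|x_0-y_0|>\omega_*+\tilde P+\tfrac12m(t_0)-\tfrac32b_1\geq\omega_*+\tilde P+c(\theta_0)b_0 .
\]
This contradicts \eqref{e:bad} and completes the proof of Theorem \ref{t:modulus}. \qed

\section{Proofs by Approximation}

We return to level set flows, which need not be thin.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $L_0$ be the Lipschitz constant of $u$ in $B_{2\varrho}$, and fix $L_0<L_1<L_2<L$. Cover $Q$ by the interiors of finitely many rescaled copies of $\Omega$, so small that the corresponding copies of $[-1,1]\times\overline B_2$ lie in $(0,\infty)\times B_{2\varrho}$. We will apply Theorem \ref{t:modulus} in each copy, with the rescaled values of $L_1$ and $L_2$.

Let $\mathcal K\subset(0,\infty)\times\R^d$ be compact and let $\varepsilon'>0$. By Lemma \ref{l:stability}, if $\varepsilon$ is small then, within $\mathcal K$,
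\[
\{U\geq\gamma\}\subseteq\{t<u(x)+\varepsilon'\},\qquad\{U\leq\gamma\}\subseteq\{t>u(x)-\varepsilon'\}
\]
for $\gamma=0$. By continuity of $U$, the same holds for all $\gamma$ in some interval $(-\gamma_0,\gamma_0)$. For suitable $\mathcal K$ and $\varepsilon'$ this gives \eqref{e:hyp1} and \eqref{e:hyp2} in each copy. So Theorem \ref{t:modulus} applies to almost every level $\gamma\in(-\gamma_0,\gamma_0)$.

Let $(t+\tau,x)$ and $(t,y)$ lie in one copy of $\Omega$, with $\tau>0$ and $L|x-y|\leq\tau$. If \eqref{e:meanconvex} failed, one of these levels would satisfy $U(t+\tau,x)>\gamma>U(t,y)$. Then $\tau\leq L_2|x-y|<\tau$, which is absurd. For general points of $Q$, we subdivide the segment joining them.
\end{proof}

For Theorem \ref{t:unique} we also need to know what happens just after a regular point. This is the purpose of the drift.

\begin{lemma}\label{l:regular}
Let $(t_0,x_0)$ be regular and let $\eta>0$. In suitable orthonormal coordinates $x=(x',x_d)$, and in some space-time neighborhood of $(t_0,x_0)$,
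\[
E_t=\{x_d<f_-(t,x')\},\qquad F_t=\{x_d\leq f_+(t,x')\},
\]
where $f_-\leq f_+$ are Lipschitz in $(t,x')$ and $\eta$-Lipschitz in $x'$.
\end{lemma}

\begin{proof}
After rescaling, the initial data are as close as we like to the stationary half-space $\{x_d<0\}$, and the point in question is $(1,0)$. Translated with velocity $-e_d$, this half-space has the $1$-Lipschitz arrival time $-x_d$. So does its complement, translated with velocity $e_d$, with arrival time $x_d$. The proof of Theorem \ref{t:main} applies to both translated flows.

It shows that, for any given $\eta'>0$, the inner and outer flows are each invariant near $(1,0)$ under the moves
\[
(t,x)\mapsto(t\pm\tau,\ x-\tau e_d+w),\qquad\tau>0,\quad|w|\leq(1-\eta')\tau .
\]
Composing a forward and a backward move, we may replace $t\pm\tau$ by any time in $[t-\tau,t+\tau]$. Thus both flows are Lipschitz subgraphs, with Lipschitz constant in $x'$ tending to zero with $\eta'$.
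\end{proof}

\section{Uniqueness through Singularities}

As in \cite{HW}, we measure the gap between the inner and outer flows by a time shift near singular points, and by a translation near regular points. The two measurements interact through the kernel, and the following lemma controls this.

\begin{lemma}\label{l:local}
Let $Z\Subset Z'$ be bounded open sets, let $\psi$ be smooth and positive on $\overline{Z'}$, and let $\eta\in(0,1)$. There are $\rho,\epsilon>0$ with the following property. Let $\mathcal A$ and $\cG$ be subsolutions near $[t_-,t_+]$, let $E_t=\R^d\setminus G_t$, and let $t_+-t_-\leq\epsilon$ and $0<\tau\leq\epsilon$. Suppose that for all $t\in[t_-,t_+]$:
\begin{itemize}
\item[(i)] $\dist(x,G_t)>\tau\psi(x)$ for $x\in A_t\cap\overline{Z'}$, provided $t=t_-$ or $x\notin Z$;
\item[(ii)] $\big\|K^{>\rho}*\int_{t_-}^t(\1_{A_{t'}}-\1_{E_{t'}})\,dt'\big\|_{C^2(\overline{Z'})}\leq\epsilon\tau$.
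\end{itemize}
Then $\dist(x,G_t)\geq(1-\eta)\tau\psi(x)$ for all $x\in A_t\cap Z$ and $t\in[t_-,t_+]$.
\end{lemma}

\begin{proof}
Choose $\rho\leq1$ so that the $4\rho$-neighborhood of $Z$ lies in $Z'$. Let $\chi^+\geq\1_{\mathcal A}$ and $\chi^-\leq1-\1_\cG$ be continuous approximations as in Lemma \ref{l:tail}, and set
\[
\Phi=\Big(1-\frac\eta2\Big)\tau\psi-2K^{>\rho}*\Big(\int_{t_-}^{t_1}\chi^+\,dt-\int_{t_-}^{t_2}\chi^-\,dt\Big)-C_1\tau(t_2-t_-).
\]
Given $C_1$, if $\epsilon$ is small then $(1-\eta)\tau\psi\leq\Phi\leq\tau\psi$ for $t_1=t_2$.

Suppose that $\dist(x,G_t)>\Phi(t,t,x)$ fails for some $x\in A_t\cap\overline{Z'}$, and let $\bar t$ be the first such time. By (i) and Lemma \ref{l:ball}, the weak inequality holds up to time $\bar t$. Let $a=\frac18\tau\min\psi$. By compactness there is $\lambda>0$ such that $\dist(x,G_{t_2})>\Phi-a$ whenever $x\in A_{t_1}\cap\overline{Z'}$, $t_-\leq t_2\leq\bar t$ and $|t_1-t_2|\leq\lambda$. We may also assume that $\dist(x,G_{t_2})>\Phi$ if, in addition, $t_2=t_-$ or $x\notin Z$. Then $\Phi-a(t_1-t_2)^2/\lambda^2$ has a first contact.

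Apply Proposition \ref{p:contact} with $g=0$, $\bar a=C\tau$ and $b=C\tau r$, where $r$ is a small constant depending on $\psi$ and $\rho$. The nonlocal terms cancel, leaving $-C_1\tau\geq-C\tau$. This is false for large $C_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unique}]
Suppose that every point of $\Gamma_T$ is of one of the three types. Shift time so that $T=0$, and let $\cF=\{U\geq0\}$ and $\cG=\{U\leq0\}$. We show that $\Gamma$ has no interior points shortly after time $0$.

\emph{Step 1: the structure of $\Gamma_0$.} In a neighborhood given by Lemma \ref{l:regular}, we have $f_-=f_+$ for $t\leq0$, since $\Gamma$ has no interior before time $0$. The speed is bounded in such a neighborhood. By Corollary \ref{c:nbhd}, it contains no point of $\Gamma_0$ of mean convex or mean concave type. Hence the set $S$ of nonregular points of $\Gamma_0$ is compact.

The flow cannot be both mean convex and mean concave near a point of $S$, because $\Gamma$ would then contain a neighborhood of that point. So $S$ splits into disjoint compact sets $S_+$ and $S_-$, of mean convex and mean concave type. Let $N_\varrho$ denote the open $\varrho$-neighborhood of a set. There are $\varrho,c>0$ such that $N_{6\varrho}(S_+)$ and $N_{6\varrho}(S_-)$ are disjoint, and such that, for small times, $\pm U$ is mean convex with speed $c$ in $N_{6\varrho}(S_\pm)$. In $N_{6\varrho}(S_+)$, \eqref{e:meanconvex} has the following consequence:
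\begin{equation}\label{e:diamond}
x\in F_{t+\tau},\quad y\in G_t,\quad|x-y|\leq\frac{c\tau}2\quad\Longrightarrow\quad\Big\{t+\frac\tau2\Big\}\times B_{c\tau/4}\Big(\frac{x+y}2\Big)\subseteq\operatorname{int}\Gamma .
\end{equation}

We also have $|\Gamma_0|=0$. Indeed, the regular part lies in countably many Lipschitz graphs. At a point of $S$, Lemma \ref{l:stability} shows that the rescalings of $\Gamma_0$ along the blow-up sequence eventually avoid a fixed ball, disjoint from $\{u=1\}$. So no point of $S$ is a density point of $\Gamma_0$.

\emph{Step 2: the size of the gap.} For small $t_*>0$ define
\begin{align*}
\Theta&=\sup\{t'-t:\ (t,x),(t',x)\in\Gamma,\ |t|,|t'|\leq t_*,\ x\in N_{3\varrho}(S)\},\\
D_j&=\sup\{r:\ B_r(x)\subseteq\Gamma_t,\ 0\leq t\leq t_*,\ x\notin N_{j\varrho}(S)\},\qquad j=1,2,
\end{align*}
with $\sup\emptyset=0$, and let $\Delta=\Theta+D_2$. Then $\Delta\to0$ as $t_*\to0$, and it is enough to show that $\Delta=0$ for some $t_*$. Suppose instead that $\Delta>0$ for all $t_*$.

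Cover $\Gamma_0\setminus N_\varrho(S)$ by finitely many neighborhoods from Lemma \ref{l:regular}. In these the graphs move with speed at most some $C$, so a ball $B_r(x)\subseteq\Gamma_t$ forces $x\in\Gamma_{t'}$ for $t-r/C\leq t'\leq t$. Hence $D_1\leq C\Delta$.

Now fix a small $\eta>0$. The constants $C$ below do not depend on $\eta$, and $o(1)$ refers to $t_*\to0$ with $\eta$ fixed. Cover $\Gamma_0\setminus N_{2\varrho}(S)$ by finitely many balls $B_{r_i}(x_i)$ such that $B_{4r_i}(x_i)$ is disjoint from $N_\varrho(S)$ and Lemma \ref{l:regular} holds there with this $\eta$. In $B_{3r_i}(x_i)$ we have $f_+-f_-\leq3D_1\leq C\Delta$.

Let $\Sigma=\bigcup_{|t|\leq t_*}\Gamma_t$. Then $|\Sigma|\to|\Gamma_0|=0$. A point of $N_{3\varrho}(S)$ spends time at most $\Theta$ in $\Gamma$, and the rest of $\Gamma$ lies between the graphs. Therefore
\begin{equation}\label{e:gapvolume}
\int_{-t_*}^{t_*}|\Gamma_t|\,dt=o(1)\,\Delta .
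\end{equation}

\emph{Step 3: the regular part.} In the $i$-th ball, let $\tau=C\Delta$ with $C$ so large that $f_+-f_-\leq\tau/2$, and let $A_t=F_t-\tau e_d$. For $x\in A_t\cap\overline B_{2r_i}(x_i)$, the distance from $x$ to $G_t$ is at least $\tau/3$ for $0\leq t\leq t_*$, and at least $(1-\eta)\tau$ for $t=0$.

Apply Lemma \ref{l:local} on $[0,t_*]$ with $Z=B_{3r_i/2}(x_i)$ and $Z'=B_{2r_i}(x_i)$. We take $\frac14\leq\psi\leq1-2\eta$, with $\psi=\frac14$ outside $Z$ and $\psi=1-2\eta$ on $B_{5r_i/4}(x_i)$. Condition (ii) holds for small $t_*$: the translation contributes $O(\tau t_*)$, and $\Gamma$ contributes $o(1)\Delta$ by \eqref{e:gapvolume}. A point on the graph of $f_+-\tau$ is within $\tau-(f_+-f_-)$ of $G_t$. So the lemma gives $f_+-f_-\leq3\eta\tau$ in $B_{r_i}(x_i)$. Hence
\begin{equation}\label{e:D2}
D_2\leq C\eta\Delta .
\end{equation}

\emph{Step 4: the singular part.} Let $\tau=8D_2/c+\eta\Delta$. We claim that $\Theta\leq\tau$. By symmetry it is enough to consider $S_+$. By \eqref{e:diamond}, two different points of $\Gamma$ over the same $x$ both have nonnegative times. So we may assume $\tau<t_*$.

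Apply Lemma \ref{l:local} on $[-\tau,t_*-\tau]$ with $A_t=F_{t+\tau}$, $Z=N_{3\varrho}(S_+)$, $Z'=N_{5\varrho}(S_+)$ and $\psi=c/2$. If (i) failed, \eqref{e:diamond} would give either an interior point of $\Gamma$ before time $0$, or $D_2\geq c\tau/4$. Both are impossible. For (ii), write
\[
\int_{-\tau}^t(\1_{F_{t'+\tau}}-\1_{E_{t'}})\,dt'=\int_{-\tau}^t\1_{\Gamma_{t'}}\,dt'+\int_t^{t+\tau}\1_{F_{t'}}\,dt'-\int_{-\tau}^0\1_{F_{t'}}\,dt' .
\]
The last two terms cancel outside $\Sigma$. By \eqref{e:gapvolume}, the $L^1$ norm of this function is at most $o(1)\Delta+\tau|\Sigma|=o(1)\tau$, which gives (ii). The lemma shows that $F_{t+\tau}\cap Z\subseteq E_t$, and the claim follows.

Combining the claim with \eqref{e:D2} gives $\Delta\leq C\eta\Delta$. For small $\eta$ this is a contradiction.
\end{proof}

\appendix
\section{Viscosity Solutions}

We use the following results of Imbert \cite{Imb} on the level set equation
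\[
\partial_tU=-H_s\big(x,\{U(t,\cdot)\geq U(t,x)\}\big)\,|\nabla U|;
\]
see also \cite{CMP} and the appendix of \cite{Cam}.
\begin{enumerate}
\item Bounded Lipschitz initial data give a unique bounded continuous viscosity solution, which is Lipschitz in space. A bounded subsolution stays below a bounded supersolution if they are separated at time zero by a Lipschitz function.
\item The indicator of $\{U\geq\gamma\}$ is a viscosity subsolution. It is the largest among indicators of closed sets whose initial slice lies in $\{U(0,\cdot)\geq\gamma\}$. The same holds for $\{U\leq\gamma\}$.
\item The upper half-relaxed limit of a bounded sequence of subsolutions is a subsolution.
\end{enumerate}

\begin{lemma}\label{l:levelsub}
The sets $\{U\geq\gamma\}$ and $\{U\leq\gamma\}$ are subsolutions in the sense of Definition \ref{d:sub}, with $e=0$.
\end{lemma}

\begin{proof}
Let $\cF$ be one of these sets. For a smooth test function with a two-sided maximum, the viscosity inequality is \eqref{e:visc} with $F_t$ replaced by a sublevel set of $\varphi$ in a small ball. Letting the radius of that ball tend to zero gives \eqref{e:visc}.

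In the general case, normalize $\varphi(t,x)=0$ and let
\[
\tilde\varphi(t',x')=(\partial_t\varphi(t,x)+\eta)(t'-t)+\nabla\varphi(t,x)\cdot(x'-x)-C|x'-x|^2 .
\]
This has a strict local maximum on $\cF\cap\{t'\leq t\}$ at $(t,x)$. By comparison with shrinking balls, $(t,x)$ is a limit of earlier points of $\cF$. Hence $\tilde\varphi-\eta'/(t-t')$ has local maxima on $\cF\cap\{t'<t\}$ which converge to $(t,x)$ as $\eta'\to0$. The exterior balls at these points have a uniform radius and $\cF$ is closed, so \eqref{e:visc} passes to the limit by Fatou's lemma. Finally let $\eta\to0$.
\end{proof}

Since $\{U=\gamma\}$ has positive measure for at most countably many $\gamma$, all other levels give thin flows.

\begin{lemma}\label{l:stability}
Let the initial data of $U_n$ be $\varepsilon_n$-close to $M$ with $\varepsilon_n\to0$, where $M$ is the interior of its closure. Let $U$ define the flow of $(M,\overline M)$. Then every limit of points of $\{U_n\geq0\}$ lies in $\{U\geq0\}$, and every limit of points of $\{U_n\leq0\}$ lies in $\{U\leq0\}$.
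\end{lemma}

\begin{proof}
By (3), the indicator of the set of limit points of $\{U_n\geq0\}$ is a viscosity subsolution. By Lemma \ref{l:ball}, its initial slice lies in $\overline M$. Now apply (2). The second statement is symmetric.
\end{proof}

The last lemma is known for bounded sets \cite{CDNV,CN22}, and the proof for cylinders is the same.

\begin{lemma}\label{l:cylinder}
Let $M=M'\times\R^{d-k}$, where $1\leq k\leq d$ and $M'\subset\R^k$ is a smooth bounded open set. If $H_s>0$ on $\partial M$, then $M$ is strictly mean convex.
\end{lemma}

\begin{proof}
Let $0<c<c'<\min_{\partial M}H_s$, and let $\mathbf d$ be the signed distance to $\partial M$, positive in $M$. For small $|\gamma|$ and $t$, the sets $\{\mathbf d>\gamma+c't\}$ are smooth and have curvature at least $c'$, so they are supersolutions. Letting $\gamma\uparrow0$, comparison gives $F_\tau\subseteq\{\mathbf d\geq c'\tau\}$ for small $\tau$.

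By comparison and translation invariance, $F_{t+\tau}+\overline B_{c\tau}\subseteq E_t$ for all $t\geq0$ and small $\tau>0$. Iterating extends this to all $\tau>0$. It follows that $u(x)=\sup(\{0\}\cup\{t:x\in F_t\})$ is finite and $1/c$-Lipschitz, with $E_t=\{u>t\}$ and $F_t=\{u\geq t\}$ for $t>0$.
\end{proof}

\end{document}
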